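\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\swapnumbers
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem*{result}{Result}
\theoremstyle{definition}
\newtheorem{dfn}[equation]{Definition}
\newtheorem{rem}[equation]{Remark}

\newcommand{\mg}{\mathfrak g}
\newcommand{\mt}{\mathfrak t}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\MM}{\mathcal M}
\newcommand{\mU}{\mathcal U}
\newcommand{\mE}{\mathcal E}
\newcommand{\mL}{\mathcal L}
\newcommand{\mO}{\mathcal O}
\newcommand{\mC}{\mathcal C}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\SU}{SU}
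\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Symp}{Sp}

\begin{document}

\title[Finite spectral isolation of bi-invariant metrics]{Finitely Many Eigenvalues Isolate Bi-invariant Metrics Among All Riemannian Metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{58J53, 53C24, 22E46}
\keywords{Laplacian, finite part of the spectrum, compact Lie group, bi-invariant metric, stability}

\begin{abstract}
Let $g_0$ be a bi-invariant metric on a compact simple Lie group other than $\SU(2)$. We prove that finitely many Laplace eigenvalues, without their multiplicities, determine $g_0$ up to isometry among all Riemannian metrics in a $C^1$-neighborhood, and we give a stability estimate. No assumption is made on the symmetry or the volume of the competing metric. The same holds for any bi-invariant metric with commensurable eigenvalues on a compact connected Lie group with no direct factor $\SU(2)$. An equivariant form of the theorem applies to every bi-invariant metric and contains the isolation theorem of Gordon, Schueth and Sutton, with its volume hypothesis removed.
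\end{abstract}

\maketitle

\section{Introduction}

\noindent
Let $0=\lambda_0(g)<\lambda_1(g)\le\lambda_2(g)\le\cdots$ be the {\bf spectrum} of a closed connected Riemannian manifold with metric $g$, that is, the eigenvalues of the Laplacian $\Delta_g$ on functions, repeated according to multiplicity. The metric is {\bf spectrally isolated} in a class of metrics if every nearby member of the class with the same spectrum is isometric to it. One of the aims of inverse spectral geometry is to find out which metrics have this property, and how much of the spectrum is needed.

Isolation among arbitrary metrics was established for round spheres by Tanno \cite{Ta}, for flat metrics by Kuwabara \cite{Ku}, and for hyperbolic metrics by Sharafutdinov \cite{Sh}; see \cite{DDMO} for recent progress in variable negative curvature. These theorems use the entire spectrum.

For bi-invariant metrics on compact Lie groups, attention has centered on left-invariant competitors. Schueth \cite{Sch} ruled out continuous isospectral deformations in this class. Gordon, Schueth and Sutton \cite{GSS} then proved that a left-invariant metric close to a bi-invariant metric $g_0$ must equal $g_0$ if its volume is not larger and it has the same first $N$ distinct eigenvalues, where $N$ depends on $g_0$. Within the left-invariant class, the full spectrum determines $g_0$ globally on $\SU(2)$ and $\SO(3)$, by work of Schmidt and Sutton (see \cite{La2}), and on $\Symp(l)$, by work of Lauret \cite{La1}. It was conjectured in \cite{GSS} that $g_0$ is spectrally isolated among all metrics on the group.

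We ask for more than this conjecture does: is a \emph{finite} part of the spectrum still enough when the competitor is arbitrary? Finitely many equations would then have to single out one point of an infinite dimensional space. This cannot happen globally, because in dimension at least three any finite part of the spectrum can be prescribed \cite{CdV}. We show that it does happen locally.

We give the set $\MM(G)$ of smooth Riemannian metrics on $G$ the $C^1$-topology. A bi-invariant metric is called {\bf rational} if the ratios of its non-zero eigenvalues are rational. All bi-invariant metrics on a simple group are rational, as is the Killing metric of a semisimple group. On any compact connected group the rational metrics are dense among the bi-invariant ones.

\begin{result}
Let $g_0$ be a bi-invariant metric on a compact connected Lie group $G$ of dimension at least two. In {\rm(1)} and {\rm(2)} assume that $g_0$ is rational and that $\SU(2)$ is not a direct factor of $G$.
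\begin{enumerate}
\item There are an integer $N$ and a neighborhood $\mU$ of $g_0$ in $\MM(G)$ such that any $g\in\mU$ whose first $N$ distinct non-zero eigenvalues are eigenvalues of $g_0$ is isometric to $g_0$. {\rm(}See Corollary~\ref{cor:main}.{\rm)}
\item There is a constant $C$ such that every $g\in\mU$ satisfies
$$\|F_*g-g_0\|_{H^{-1}}^2\le C\max_{k\le N}|\lambda_k(g)-\lambda_k(g_0)|$$
for some diffeomorphism $F$ of $G$. {\rm(}See Theorem~\ref{thm:main}.{\rm)}
\item For arbitrary $G$ and $g_0$, both statements hold among the metrics invariant under left translation by any subgroup $K$ that is admissible in the sense of Definition~\ref{def:adm}. One may always take $K=G$, or the kernel of the adjoint action on a simple ideal of the Lie algebra.
\end{enumerate}
\end{result}

\noindent
The case $K=G$ of (3) is the main theorem of \cite{GSS} without the volume hypothesis. We have not been able to decide whether (1) holds, with no symmetry assumption, for irrational metrics or in the presence of a direct factor $\SU(2)$. On $\SU(2)$ itself, (3) covers the metrics invariant under $\pm1$. The proof gives no explicit value of $N$.

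The first variation of the eigenvalues cannot prove the Result. On $\Symp(l)$, for instance, the central element $-1$ acts by a scalar on each eigenspace, so every odd perturbation of the metric preserves the whole spectrum to first order. We work with the second variation. From a sequence of counterexamples we extract a non-zero tensor of class $H^{-1}$ whose second variation is at most of the order of the eigenvalue. We show that such a tensor gains half a derivative. This is just enough to control the small denominators in the second variation, and to conclude that the tensor integrates to zero along geodesics. It must then be a Lie derivative of $g_0$, which our choice of gauge excludes.

Section~\ref{sec:main} reduces the main theorem to a statement about the limiting tensor. Sections~\ref{sec:reg}, \ref{sec:zero} and~\ref{sec:alg} carry out the three steps in the proof of that statement.

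\section{Proof of the main theorem}\label{sec:main}

\noindent
Throughout, $G$ is a compact connected Lie group of dimension $n\ge2$ with a bi-invariant metric $g_0=\la\,,\ra$. Let $X_1,\dots,X_n$ be an orthonormal basis of the Lie algebra $\mg$ of left-invariant vector fields, and let $\theta=(\theta^1,\dots,\theta^n)$ be the dual coframe. Repeated frame indices are summed, so $\Delta_0=-X_aX_a$. Tensors are identified with their components in this frame, and $\Delta_0$ acts on them componentwise. Integrals over $G$ refer to the Haar probability measure, $\|\cdot\|$ is the $L^2$-norm, and $\|f\|_{H^t}=\|(1+\Delta_0)^{t/2}f\|$. A function or tensor has {\bf frequency} $J$ if $\Delta_0$ acts on it by $J^2$. We fix a real orthonormal eigenbasis $\phi_k$, with eigenvalues $\lambda_k=\lambda_k(g_0)$.

Let $\mt$ be the Lie algebra of a maximal torus and $\Lambda\subset\mt$ its character lattice, so that $\zeta\in\mt$ acts on a vector of weight $j$ by $i\la j,\zeta\ra$. Let $\rho$ be half the sum of the positive roots. We use the same letter for a dominant weight $\pi\in\Lambda$ and the corresponding irreducible representation, of dimension $d_\pi$. Its matrix coefficients span a space $E_\pi$ of dimension $d_\pi^2$, on which $\Delta_0$ acts by $\lambda_\pi=|\pi+\rho|^2-|\rho|^2$. The orthogonal projection onto $E_\pi$ is denoted $\Pi_\pi$.

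\begin{dfn}\label{def:adm}
Let $K$ be a closed normal subgroup of $G$, and let $\Lambda_K\subset\Lambda$ be generated by the weights of the representations of $G/K$. We call $K$ {\bf admissible} if
\begin{enumerate}
\item[(A1)] the numbers $\la j,j'\ra$, with $j\in\Lambda$ and $j'\in\Lambda_K$, lie in a discrete subgroup of $\R$;
\item[(A2)] $G/K$ has no direct factor isomorphic to $\SU(2)$.
\end{enumerate}
We write $\MM^K(G)\subset\MM(G)$ for the set of metrics invariant under left translation by $K$.
\end{dfn}

The group $G$ is admissible. So is the kernel of the adjoint action on a simple ideal, for then $\Lambda_K$ is the root lattice of that ideal and $G/K$ has no center. Since $\lambda_{\pi+\nu}-\lambda_\pi-\lambda_\nu=2\la\pi,\nu\ra$, the trivial group satisfies (A1) exactly when $g_0$ is rational.

Fix an admissible $K$. All tensors and vector fields below are invariant under left translation by $K$; eigenfunctions need not be. After rescaling $g_0$ we may assume that $\lambda_1\ge1$ and $\la\Lambda,\Lambda_K\ra\subset\Z$. Then
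\begin{equation}\label{eq:int}
\lambda_{\pi+j}-\lambda_\pi=\la2\pi+2\rho+j,j\ra\in\Z\qquad(j\in\Lambda_K).
\end{equation}

We collect some standard facts. Let $A,A'$ be left-invariant differential operators; they preserve each $E_\pi$. If $\phi$ runs through an orthonormal basis of $E_\pi$, the function $\sum A\phi\,\overline{A'\phi}$ is left-invariant, hence constant. So for functions $f,f'$,
\begin{equation}\label{eq:hom}
\sum_\phi\la fA\phi,f'A'\phi\ra=\la f,f'\ra\Tr(A'^*A\upharpoonright E_\pi).
\end{equation}
The Leibniz rule gives
\begin{equation}\label{eq:comm}
[\Delta_0,fA]=(\Delta_0f)A-2(X_af)X_aA.
\end{equation}
On the tensor product of the spaces of frequencies $J$ and $J'$, the operator $X_a\otimes X_a$ has norm at most $JJ'$. Hence a product of functions of these frequencies contains only frequencies between $|J-J'|$ and $J+J'$. We call this the \emph{triangle inequality}. Finally, the local Weyl law (see \cite[Chapters 14 and 15]{Zw}) says that for $\chi\in C_c([0,\infty))$, as $R\to\infty$,
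\begin{equation}\label{eq:weyl}
R^{-n-m}\Tr\bigl(X_{a_1}\cdots X_{a_m}\,\chi(\sqrt{\Delta_0}/R)\bigr)\longrightarrow
c_G\int_\mg(i\xi_{a_1})\cdots(i\xi_{a_m})\,\chi(|\xi|)\,d\xi,
\end{equation}
with $c_G>0$. By \eqref{eq:hom} and \eqref{eq:weyl} there are $c,C,R_0>0$ such that every symmetric tensor $h\in L^2$ satisfies
\begin{equation}\label{eq:two}
cR^{n+4}\|h\|^2\le\sum_{\lambda_k\le R^2}\|h^{ab}X_aX_b\phi_k\|^2\le CR^{n+4}\|h\|^2\qquad(R\ge R_0).
\end{equation}

Next we choose a gauge. To a metric $g$, with inverse matrix $g^{ab}=g(\theta^a,\theta^b)$, we attach
$$\sigma=\det(g^{ab})^{-1/2},\qquad u^{ab}=\sigma(g^{ab}-\delta^{ab}),\qquad v^b=X_a(\sigma g^{ab})=X_au^{ab}+X_b\sigma.$$
Thus $\sigma$ is the volume density of $g$ relative to $g_0$, $v=\sigma\operatorname{div}_g\theta$, and
\begin{equation}\label{eq:D}
\sigma(\Delta_g-\Delta_0)=-u^{ab}X_aX_b-v^bX_b.
\end{equation}
For a vector field $Y$ and a symmetric tensor $h$ put
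$$(\mL Y)^{ab}=X_aY^b+X_bY^a,\qquad(\beta h)^b=X_ah^{ab}-\tfrac12X_b\tr h.$$
The tensor $\mL Y$ is the Lie derivative of $g_0$ along $Y$. Both operators preserve frequency, and $(\beta\mL Y)^b=-\Delta_0Y^b+[X_a,X_b]Y^a$. We can therefore fix $J_0$ such that the elliptic operator $\beta\mL$ is invertible at every frequency $J>J_0$. Let $\mE$ be the finite dimensional space spanned by the vector fields of frequency at most $J_0$. Note that $\ker\mL\subset\mE$. Fix also $p\in(n,\infty)$.

\begin{lem}\label{lem:gauge}
Let $g_s\to g_0$ in $\MM^K(G)$. For large $s$ there are diffeomorphisms $F_s$, commuting with left translation by $K$ and tending to the identity in $C^1$, such that $(F_s)_*g_s\to g_0$ in $W^{1,p}$ and the quantities attached to $(F_s)_*g_s$ satisfy
$$u_s\perp\mL\mE,\qquad v_s=\sigma_s\cdot(\kappa_s\circ F_s^{-1})\quad\text{with }\kappa_s\in\mE,\ \kappa_s\to0.$$
\end{lem}

\begin{proof}
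For small $Y\in W^{2,p}$ the map $F(x)=x\exp Y(x)$ is a $C^1$-diffeomorphism commuting with $K$, and
$F^*\theta=e^{-\ad Y}\theta+\frac{1-e^{-\ad Y}}{\ad Y}\,dY$.
For $Z\in\mE$ put
\begin{align*}
T(g,Y)&=\operatorname{div}_gF^*\theta\in L^p,\\
\Psi(g,Y)(Z)&=\int_G\bigl(g(F^*\theta^a,F^*\theta^b)-\delta^{ab}\bigr)\,\bigl((\mL Z)^{ab}\circ F\bigr)\,\sigma .
\end{align*}
These depend smoothly on $(g,Y)\in W^{1,p}\times W^{2,p}$ and vanish at $(g_0,0)$. If $\tilde\sigma,\tilde u,\tilde v$ are attached to $F_*g$, then $T=(\tilde v/\tilde\sigma)\circ F$ and $\Psi(Z)=\la\tilde u,\mL Z\ra$. The derivatives in $Y$ at $(g_0,0)$ are $\beta\mL Y$ and $\la\mL Y,\mL Z\ra$ respectively. So the $Y$-derivative of $(T\bmod\mE,\Psi)$ is an isomorphism from $W^{2,p}\cap(\ker\mL)^\perp$ onto $(L^p/\mE)\oplus(\mE/\ker\mL)^*$. The implicit function theorem gives $Y_s\to0$ with $\Psi(g_s,Y_s)=0$ and $\kappa_s:=T(g_s,Y_s)\in\mE$. The last equation is a semilinear elliptic system for $Y_s$ with smooth data, so $Y_s$ is smooth.
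\end{proof}

The linearization of \eqref{eq:D} at $g_0$ is $D_u=-u^{ab}X_aX_b-(\beta u)^bX_b$. For $u\in H^{-1}$ with $\beta u\in\mE$ we define, using the Hilbert--Schmidt norm,
$$P_u(\pi,\nu)=d_\pi^{-2}\|\Pi_\nu D_u\Pi_\pi\|_{HS}^2,\qquad
S_u(\pi)=\sum_{\nu:\ \lambda_\nu\ne\lambda_\pi}\frac{P_u(\pi,\nu)}{\lambda_\nu-\lambda_\pi}.$$
The series converges absolutely because $D_uE_\pi\subset H^{-1}$. Write $u_\mu=\Pi_\mu u$. The map $u\mapsto\Pi_\nu D_u\Pi_\pi$ is equivariant under left translations, so Schur's Lemma gives
\begin{equation}\label{eq:add}
P_u=\sum_\mu P_{u_\mu},\qquad S_u=\sum_\mu S_{u_\mu}.
\end{equation}
Only representations $\mu$ of $G/K$ occur, and $P_{u_\mu}(\pi,\nu)=0$ unless $\nu-\pi$ is a weight of $\mu$. By \eqref{eq:int}, all denominators that contribute to $S_u$ are integers.

\begin{dfn}\label{def:weak}
A real symmetric tensor $u\in H^{-1}$ with $\beta u\in\mE$ is {\bf weakly isospectral} if
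\begin{enumerate}
\item[(W1)] $P_u(\pi,\nu)=0$ whenever $\lambda_\pi=\lambda_\nu$;
\item[(W2)] there is a constant $C$ with $S_u(\pi)\le C\lambda_\pi$ for all $\pi$.
\end{enumerate}
\end{dfn}

\begin{prop}\label{prop:rigid}
A weakly isospectral tensor that is orthogonal to $\mL\mE$ is zero.
\end{prop}

The proof occupies Sections~\ref{sec:reg}--\ref{sec:alg}. Granting it, we obtain the main theorem.

\begin{thm}\label{thm:main}
Let $g_0$ be a bi-invariant metric on $G$, and let $K$ be admissible. There are an integer $N$, a constant $C$ and a neighborhood $\mU$ of $g_0$ in $\MM^K(G)$ such that for every $g\in\mU$ there is a diffeomorphism $F$, commuting with left translation by $K$, with
$$\|F_*g-g_0\|_{H^{-1}}^2\le C\max_{k\le N}|\lambda_k(g)-\lambda_k(g_0)|.$$
\end{thm}

\begin{cor}\label{cor:main}
The neighborhood $\mU$ can be chosen so that any $g\in\mU$ whose first $N$ distinct non-zero eigenvalues are eigenvalues of $g_0$ is isometric to $g_0$. If $K=G$, then $g=g_0$.
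\end{cor}

To deduce the corollary, use the min-max principle to shrink $\mU$ so that, for each $k\le N$, the only eigenvalue of $g_0$ that $\lambda_k(g)$ can equal is $\lambda_k(g_0)$. When $K=G$, the map $F$ is a right translation and so preserves $g_0$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If the theorem is false, there are metrics $g_s\to g_0$ that violate the inequality with $N=C=s$ for every allowed $F$. Replace $g_s$ by the metric $(F_s)_*g_s$ of Lemma~\ref{lem:gauge}, and put
$$\delta_s=\|u_s\|_{H^{-1}}+\|\kappa_s\|\longrightarrow0.$$
As matrices, $g_s-g_0=-\sigma_s^{-1}g_su_s$. Multiplication by a $W^{1,p}$ function is bounded on $H^1$, hence on $H^{-1}$, so $\|g_s-g_0\|_{H^{-1}}\le C\delta_s$. Therefore $\delta_s>0$ and
\begin{equation}\label{eq:close}
\lambda_k(g_s)-\lambda_k=o(\delta_s^2)\qquad\text{for each }k.
\end{equation}
We pass to subsequences without further mention.

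\smallskip
\emph{The limit.} We may assume that $u_s/\delta_s$ converges weakly in $H^{-1}$ to a tensor $u\perp\mL\mE$, and that $\kappa_s/\delta_s\to v\in\mE$. Then $v_s/\delta_s\to v$ uniformly. We have $\sigma_s=1-\frac12\tr u_s+O(|u_s|^2)$ and
$$\|u_s\|^2\le\|u_s\|_{H^{-1}}\|u_s\|_{H^1}=o(\delta_s).$$
Hence $(\sigma_s-1)/\delta_s\to-\frac12\tr u$ as distributions, and $v=\beta u$. Let $D_s$ be the operator \eqref{eq:D} for $g_s$. For each smooth $\phi$ it follows that $D_s\phi/\delta_s\to D_u\phi$ weakly in $H^{-1}$.

\smallskip
\emph{The limit is weakly isospectral.} Fix an eigenvalue $\lambda$ of $\Delta_0$ and set
$$q_s(f,f')=\int_G\bigl(g_s^{ab}X_af\,\overline{X_bf'}-\lambda f\overline{f'}\bigr)\sigma_s .$$
If $\Delta_0\phi=\lambda\phi$, then $q_s(\phi,f)=\la D_s\phi,f\ra$. Let $\delta_sw_s$, where $w_s=w_s(\phi)$, be the component of $\phi$ that is orthogonal in $L^2(\sigma_s)$ to those eigenfunctions of $g_s$ whose indices $k$ satisfy $\lambda_k=\lambda$. The remaining eigenvalues $\lambda'$ of $g_s$ satisfy $|\lambda'-\lambda|\ge c_\lambda(1+\lambda')$ for large $s$. Expanding in eigenfunctions of $g_s$ gives $\|w_s\|_{H^1}\le C_\lambda\|D_s\phi/\delta_s\|_{H^{-1}}=O(1)$. By \eqref{eq:close} it also gives
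\begin{align}
q_s(w_s,f)&=\delta_s^{-1}\la D_s\phi,f\ra+o(1)\|f\|,\label{eq:first}\\
q_s(w_s,w_s)&=\delta_s^{-2}\la D_s\phi,\phi\ra+o(1).\label{eq:second}
\end{align}
We may assume that for all $\lambda$ and $\phi$ the sequence $w_s$ converges to some $w$, weakly in $H^1$ and strongly in $L^2$. By \eqref{eq:first}, $(\Delta_0-\lambda)w=D_u\phi$. This proves (W1). Moreover $w\perp\ker(\Delta_0-\lambda)$, since for $\phi'$ in this kernel
$\int w_s(\phi)\overline{\phi'}\sigma_s=\delta_s\int w_s(\phi)\overline{w_s(\phi')}\sigma_s\to0$.

Let $\phi$ run through an orthonormal basis of $E_\pi$, and put
$$\ell_s(\pi)=\delta_s^{-2}d_\pi^{-2}\sum_\phi\la D_s\phi,\phi\ra.$$
By \eqref{eq:hom}, the function $\ell_s$ lies in the finite dimensional space spanned by the functions $d_\pi^{-1}\tr\pi(X_aX_b)$ and $d_\pi^{-1}\tr\pi(X_a)$ of $\pi$. Each of these is at most $\lambda_\pi$ in modulus. By \eqref{eq:second} the $\ell_s$ are pointwise bounded. So we may assume that they converge in this space, and the limit satisfies $|\ell(\pi)|\le C\lambda_\pi$ with $C$ independent of $\pi$. The coefficients of $q_s$ converge uniformly, so weak lower semicontinuity gives
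$$S_u(\pi)=d_\pi^{-2}\sum_\phi\la(\Delta_0-\lambda_\pi)w,w\ra\le\lim_s\,d_\pi^{-2}\sum_\phi q_s(w_s,w_s)=\ell(\pi).$$
This proves (W2). By Proposition~\ref{prop:rigid}, $u=0$.

\smallskip
\emph{The limit cannot vanish.} From $u=0$ we get $v=0$ and $w=0$. Thus $h_s=\delta_s^{-1}(1+\Delta_0)^{-1/2}u_s$ tends weakly to zero in $L^2$, while $\|h_s\|\to1$. The commutator of $(1+\Delta_0)^{-1/2}$ with a smooth function is compact from $H^{-1}$ to $L^2$. Together with \eqref{eq:first} and $\|w_s\|\to0$, this gives
$$\|h_s^{ab}X_aX_b\phi\|^2=\|D_s\phi/\delta_s\|_{H^{-1}}^2+o(1)\le\|dw_s\|^2+o(1)=q_s(w_s,w_s)+o(1).$$
Sum over the eigenvalues up to $R^2$ and let $s\to\infty$. By \eqref{eq:two},
$$cR^{n+4}\le\sum_{\lambda_\pi\le R^2}d_\pi^2\,\ell(\pi)\le CR^{n+2}.$$
This is false for large $R$.
\end{proof}

\section{A gain of half a derivative}\label{sec:reg}

\noindent
The first step toward Proposition~\ref{prop:rigid} is to average (W2) against a weight for which all high frequencies of $u$ contribute with the same sign.

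\begin{prop}\label{prop:reg}
Every weakly isospectral tensor lies in $H^{-1/2}$.
\end{prop}

In the next two lemmas $h$ is a real symmetric tensor of frequency $J$ with $\beta h\in\mE$. Thus $\|\beta h\|\le C\|h\|$, and $\beta h=0$ if $J>J_0$. For $W\in C^1(0,\infty)$ with $W(r)=O(r^{-2})$ at infinity, put
$$\Sigma_W(h)=\sum_{\pi\ne0}d_\pi^2\,\lambda_\pi^{-(n+3)/2}\,W(\sqrt{\lambda_\pi})\,S_h(\pi)
=\sum_{\lambda_k\ne\lambda_l}\frac{\gamma_k\,x_{kl}^2}{\lambda_l-\lambda_k}.$$
Here $x_{kl}=\la D_h\phi_k,\phi_l\ra$, $\gamma_0=0$, and $\gamma_k=\lambda_k^{-(n+3)/2}W(\sqrt{\lambda_k})$ for $k\ge1$. The series converges absolutely by \eqref{eq:int} and \eqref{eq:two}. Let $\|W\|_R$ be the supremum of $|W(r)|+r|W'(r)|$ on $[R/2,2R]$. The weights we shall use are
$$W_M(r)=(1+r^2/M^2)^{-1},\qquad\text{for which }\ \|W_M\|_R\le CW_M(R).$$

\begin{lem}\label{lem:crude}
With a constant independent of $W$, $J$ and $h$,
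$$|\Sigma_W(h)|\le C\|h\|^2\sum_{R=1,2,4,\dots}\|W\|_R\,\frac{R}{(R+J)^2}.$$
\end{lem}

\begin{proof}
By a dyadic partition of unity we may assume that $W$ is supported in $[R/2,2R]$. Normalize so that $\|W\|_R=\|h\|=1$. The triangle inequality shows that
\begin{equation}\label{eq:far}
J^2/2\le\lambda_l-\lambda_k\le2J^2\qquad\text{if }x_{kl}\ne0\text{ and }\sqrt{\lambda_k}\le J/4.
\end{equation}
For $J\ge8R$, \eqref{eq:two} now gives $|\Sigma_W(h)|\le CR/J^2$.

For $J<8R$ we symmetrize. Put $\psi=-\frac12\tr h$ and $y_{kl}=\la\psi\phi_k,\phi_l\ra$. The operator $D_h+\psi\Delta_0=-X_a(h^{ab}+\psi\delta^{ab})X_b$ is symmetric, so $x_{kl}=x_{lk}+(\lambda_l-\lambda_k)y_{kl}$. Summing over pairs with $\lambda_k\ne\lambda_l$, we get
\begin{equation}\label{eq:sym}
\sum\frac{\gamma_kx_{kl}^2}{\lambda_l-\lambda_k}
=\frac12\sum\frac{\gamma_k-\gamma_l}{\lambda_l-\lambda_k}\,x_{kl}x_{lk}+\sum\gamma_kx_{kl}y_{kl}.
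\end{equation}
Only pairs with $\lambda_k,\lambda_l\le100R^2$ contribute. Over these, $\sum x_{kl}^2\le CR^{n+4}$ and $\sum y_{kl}^2\le CR^n$. Also $\gamma_k=O(R^{-n-3})$, and the difference quotient is $O(R^{-n-5})$. The Cauchy--Schwarz inequality gives $|\Sigma_W(h)|\le C/R$.
\end{proof}

\begin{lem}\label{lem:pos}
There is $c_1>0$ with the following property. For every $B\ge1$ there is $J_1>J_0$ such that
$$J\,\Sigma_{W_M}(h)\ge c_1\min(1,M/J)\,\|h\|^2\qquad\text{if }J\ge J_1\text{ and }J/B\le M\le BJ.$$
\end{lem}

\begin{proof}
Consider a sequence of triples $(h,J,M)$ with $\|h\|=1$, $J\to\infty$ and $M/J\to z\in(0,\infty)$. It suffices to show that, along a subsequence, $J\Sigma_{W_M}(h)$ has a limit which is at least $2c_1\min(1,z)$, with $c_1$ independent of the sequence.

Let $\Omega$ be the compact set of pairs $(\eta,A)$, where $\eta\in\mg$ is a unit vector and $A$ is a complex symmetric matrix of norm one satisfying
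\begin{equation}\label{eq:bianchi}
A\eta=\tfrac12(\tr A)\,\eta.
\end{equation}
Along a subsequence there is a probability measure $\mathfrak m$ on $\Omega$ such that
\begin{equation}\label{eq:defect}
J^{-m}\la X_{a_1}\cdots X_{a_m}h^{ab},h^{cd}\ra\longrightarrow\int_\Omega(i\eta_{a_1})\cdots(i\eta_{a_m})\,A^{ab}\overline{A^{cd}}\,d\mathfrak m
\end{equation}
for all $m\ge0$ and all indices. Indeed, take a matrix-valued semiclassical measure of the sequence $h$ \cite[Chapter 5]{Zw}, push it forward from $G\times\mg$ to $\mg$, and diagonalize its positive semidefinite density. The equations $\Delta_0h=J^2h$ and $\beta h=0$ give $|\eta|=1$ and \eqref{eq:bianchi}. Write $A(\xi)=A^{ab}\xi_a\xi_b$.

Let $\tau_h$ be the measure on the $(r,t)$-plane that places the mass $J^{-n-4}x_{kl}^2$ at $(\sqrt{\lambda_k}/J,(\lambda_l-\lambda_k)/J^2)$ for each pair $k,l$. We have
$$\sum_l(\lambda_l-\lambda_k)^mx_{kl}^2=\la(\ad\Delta_0)^m(D_h)\phi_k,D_h\phi_k\ra.$$
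Expanding by \eqref{eq:comm} and applying \eqref{eq:hom}, \eqref{eq:weyl} and \eqref{eq:defect}, we find that for $\chi\in C_c([0,\infty))$
$$\int\chi(r)\,t^m\,d\tau_h\longrightarrow c_G\int_\Omega\int_\mg\chi(|\xi|)\,(1+2\la\xi,\eta\ra)^m|A(\xi)|^2\,d\xi\,d\mathfrak m.$$
By the triangle inequality, $|t-1|\le2r$ on the support of $\tau_h$. Hence $\tau_h$ converges vaguely to the image of $c_G|A(\xi)|^2d\xi\,d\mathfrak m$ under the map $(|\xi|,1+2\la\xi,\eta\ra)$. This limit gives no mass to the line $t=0$.

We claim that for $\chi\in C^1_c(0,\infty)$
\begin{equation}\label{eq:pv}
J\,\Sigma_{\chi(\cdot/J)}(h)\longrightarrow c_G\int_\Omega\int_{|\xi|=1}|A(\xi)|^2\ \mathrm{p.v.}\!\int_0^\infty\frac{\chi(r)\,dr}{1+2r\la\xi,\eta\ra}\ d\xi\,d\mathfrak m.
\end{equation}
The left side is $\int_{t\ne0}r^{-n-3}\chi(r)\,t^{-1}d\tau_h$. Split it using $\varphi(t/\epsilon)$, where $\varphi$ is a smooth even function supported in $[-1,1]$ and equal to $1$ near $0$. The identity \eqref{eq:sym} remains true when the symmetric factor $\varphi((\lambda_l-\lambda_k)/\epsilon J^2)$ is inserted in each sum. So, as in Lemma~\ref{lem:crude}, the part near $t=0$ is at most $C\tau_h\{r\le C,\ |t|\le\epsilon\}^{1/2}$ in modulus, with $C$ depending on $\chi$. The upper limit of this bound tends to zero with $\epsilon$. The other part converges by vague convergence. In polar coordinates, its limit tends to the right side of \eqref{eq:pv} as $\epsilon\to0$, because the truncated integrals over $r$ are bounded uniformly in $\epsilon$ and $\la\xi,\eta\ra$. This proves the claim.

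Now cut off $W_M$ smoothly to the range $1/L\le r/J\le L$. By Lemma~\ref{lem:crude} this changes $J\Sigma_{W_M}(h)$ by $O(1/L)$, and then replacing $M$ by $zJ$ changes it by $o(1)$. On the right side of \eqref{eq:pv}, a dyadic piece of $W_z$ at scale $R$ contributes $O(RW_z(R))$ to the principal value, uniformly in $\la\xi,\eta\ra$, and this is summable over $R\in2^\Z$. So we may let $L\to\infty$. For real $b$, a residue calculation gives
$$\mathrm{p.v.}\!\int_{-\infty}^\infty\frac{dr}{(1+r^2/z^2)(1+2rb)}=\frac{\pi z}{1+4z^2b^2}.$$
Combining $\xi$ with $-\xi$, we obtain
\begin{equation}\label{eq:limit}
J\,\Sigma_{W_M}(h)\longrightarrow\frac{\pi c_G}2\int_\Omega\int_{|\xi|=1}\frac{z\,|A(\xi)|^2}{1+4z^2\la\xi,\eta\ra^2}\,d\xi\,d\mathfrak m.
\end{equation}

By \eqref{eq:bianchi}, $A$ has no mixed terms between $\eta$ and $\eta^\perp$, and $A(\eta)$ is the trace of $A$ on $\eta^\perp$. Hence $A$ does not vanish on $\eta^\perp$. Since $\Omega$ is compact, there is $c>0$ such that the integral of $|A(\xi)|^2$ over the band $|\la\xi,\eta\ra|\le\epsilon$ of the unit sphere is at least $c\epsilon$, for all $\epsilon\in(0,1]$. Taking $\epsilon=\min(1,1/z)$ in \eqref{eq:limit} finishes the proof.
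\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:reg}]
We first treat the two ranges of $M\ge R_0$ left out of Lemma~\ref{lem:pos}. Let $B\ge8$, $J\ge J_1$ and $\|h\|=1$. The constants $c,C$ in these two cases do not depend on $B$.

If $M\ge BJ$, then $\|W_M-W_{BJ}\|_R\le C\min(1,R^2/B^2J^2)$. The two lemmas give $J\Sigma_{W_M}(h)\ge c_1-C/B$.

If $M\le J/B$, write $W_M=W^{(1)}+W^{(2)}$ with $W^{(1)}(r)=\chi(r/J)W_M(r)$, where $\chi\ge0$ is a fixed smooth function equal to $1$ on $[0,1/8]$ and to $0$ beyond $1/4$. By \eqref{eq:far} all terms of $\Sigma_{W^{(1)}}(h)$ are non-negative. By \eqref{eq:two}, those with $\lambda_k\le M^2$ add up to at least $cM/J^2$. Lemma~\ref{lem:crude} gives $|\Sigma_{W^{(2)}}(h)|\le CM^2/J^3\le CM/(BJ^2)$.

Fix $B$ large. Then for all $M\ge R_0$ and $J\ge J_1$ we have $\Sigma_{W_M}(h)\ge0$, and $\Sigma_{W_M}(h)\ge c_1\|h\|^2/2J$ if in addition $J\le M$.

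Let $u=\sum_Ju_J$ be the decomposition by frequency of a weakly isospectral tensor. By \eqref{eq:add}, (W2) and Weyl's law,
$$\sum_J\Sigma_{W_M}(u_J)\le C\sum_{\pi\ne0}d_\pi^2\,\lambda_\pi^{-(n+1)/2}<\infty,$$
uniformly in $M$. To justify the order of summation, split $W_M$ into non-negative dyadic pieces, each of which involves finitely many $\pi$. By Lemma~\ref{lem:crude} the resulting double series is dominated by $CM\sum_J(1+J)^{-2}\|u_J\|^2<\infty$. By the same lemma the finitely many terms with $J<J_1$ are bounded independently of $M$. Hence $\sum_{J_1\le J\le M}\|u_J\|^2/J$ stays bounded as $M\to\infty$.
\end{proof}

\section{Vanishing along geodesics}\label{sec:zero}

\noindent
For $\xi\in\mg$ put $u_\mu(\xi)=u_\mu^{ab}\xi_a\xi_b\in E_\mu$. The vector field $\xi$ acts on $E_\mu$, and the orthogonal projection onto its kernel is the average along the geodesics $x\exp t\xi$. The next proposition therefore says that $u$ has mean zero along geodesics. This is the step in which (A1) is essential.

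\begin{prop}\label{prop:zero}
If $u$ is weakly isospectral, then $u_\mu(\xi)$ is orthogonal to $\ker(\xi\upharpoonright E_\mu)$ for all $\mu$ and all $\xi\in\mg$.
\end{prop}

\begin{proof}
Fix a dominant weight $\omega\ne0$; constants may depend on it. Among the elements of $\Lambda$ that have non-negative inner product with every positive root orthogonal to $\omega$, choose $\pi_0$ with $|\pi_0+\rho|$ minimal. Then $\pi_R=\pi_0+R\omega$ is dominant for all large integers $R$. If $\pi_R+j$ is dominant, then $\pi_0+j$ is a competitor in this minimization, so
\begin{equation}\label{eq:den}
\lambda_{\pi_R+j}-\lambda_{\pi_R}=2R\la\omega,j\ra+q(j),\qquad q(j)=|\pi_0+j+\rho|^2-|\pi_0+\rho|^2\ge0.
\end{equation}
Write $S_u=S^+-S^-$, separating the positive and negative denominators. We first show that $S^-(\pi_R)=o(R^4)$ along a subsequence.

Let $c_{\pi\mu}^\nu$ be the multiplicity of $\nu$ in $\pi\otimes\mu$. The integral kernel of $\Pi_\pi$ is $d_\pi\tr\pi(y^{-1}x)$, so the orthogonality relations give
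$\|\Pi_\nu f\Pi_\pi\|_{HS}^2=\|f\|^2d_\pi d_\nu c_{\pi\mu}^\nu/d_\mu$ for $f\in E_\mu$. Consequently
$$P_{u_\mu}(\pi_R,\pi_R+j)\le CR^4\|u_\mu\|^2\,p_{R,\mu}(j),\qquad
p_{R,\mu}(j)=\frac{d_{\pi_R+j}\;c_{\pi_R\,\mu}^{\pi_R+j}}{d_{\pi_R}\,d_\mu},$$
where $p_{R,\mu}(j)=0$ if $\pi_R+j$ is not dominant. Counting dimensions gives $\sum_jp_{R,\mu}(j)=1$.

By \cite{PRV}, $c_{\pi\mu}^{\pi+j}$ is the dimension of the space of vectors of weight $j$ in $\mu$ that are killed by $e_\alpha^{\la\pi,\alpha^\vee\ra+1}$ for every simple root $\alpha$, where $e_\alpha$ is a root vector. This and the Weyl dimension formula show that the numerator of $p_{R,\mu}(j)$ is non-decreasing in $R$. Also $d_{\pi_R}$ is a polynomial in $R$. So for large integers $M$ we have $p_{R,\mu}(j)\le Cp_{2M,\mu}(j)$ whenever $M\le R\le2M$, uniformly in $\mu$ and $j$.

By \eqref{eq:den}, a denominator can be negative only if $\la\omega,j\ra\ne0$. For such a $j$, different values of $R$ give different denominators, and these are integers by \eqref{eq:int}. The moduli of their reciprocals, for $M\le R\le 2M$, therefore add up to at most $C\log M$. A negative denominator also forces $\lambda_\mu\le4\lambda_{\pi_R}$, by the triangle inequality. Thus
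$$\frac1M\sum_{R=M}^{2M}\frac{S^-(\pi_R)}{R^4}\le Cb(M)\log M,\qquad b(M)=\frac1M\sum_{\lambda_\mu\le CM^2}\|u_\mu\|^2.$$
Proposition~\ref{prop:reg} gives $\sum_mb(2^m)<\infty$, so $\liminf_m m\,b(2^m)=0$. This produces the required subsequence.

Along it, (W2) gives $S^+(\pi_R)=o(R^4)$ as well. Fix $\mu$. For $j\perp\omega$ the denominator \eqref{eq:den} is the constant $q(j)$. Using the bound on $S^+$ if $q(j)>0$, and (W1) if $q(j)=0$, we conclude that along the subsequence
\begin{equation}\label{eq:small}
P_{u_\mu}(\pi_R,\pi_R+j)=o(R^4)\qquad(j\perp\omega).
\end{equation}

It remains to compute the limit. If $e$ is a unit highest weight vector of $\pi_R$, then
$\sum_a\|\pi_R(X_a)e-i\la\pi_R,X_a\ra e\|^2=\lambda_{\pi_R}-|\pi_R|^2=O(R)$.
Also $\|\pi_R(X_a)\|=O(R)$. A normalized trace is the average of the diagonal matrix coefficients over the orbit of $e$. This gives the classical limit (cf.\ \cite{Si})
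$$R^{-m}d_{\pi_R}^{-1}\tr\pi_R(X_{a_1}\cdots X_{a_m})\longrightarrow\int_{\Ad(G)\omega}(i\xi_{a_1})\cdots(i\xi_{a_m})\,d\xi,$$
where $d\xi$ is the invariant probability measure. By \eqref{eq:hom} and \eqref{eq:comm}, it follows that for every polynomial $\Theta$
\begin{multline*}
R^{-4}\sum_j\Theta\Bigl(\la\omega,j\ra+\frac{q(j)}{2R}\Bigr)P_{u_\mu}(\pi_R,\pi_R+j)\\
\longrightarrow\int_{\Ad(G)\omega}\bigl\la\Theta(-i\xi)\,u_\mu(\xi),u_\mu(\xi)\bigr\ra\,d\xi.
\end{multline*}
Here $j$ runs over the weights of $\mu$, and the numbers $\la\omega,j\ra$ are the eigenvalues of $-i\xi$ on $E_\mu$. Choose $\Theta$ to vanish at the non-zero ones, with $\Theta(0)=1$. Then $\Theta(-i\xi)$ is the projection onto $\ker\xi$, and by \eqref{eq:small} the limit is zero. This proves the proposition for $\xi\in\Ad(G)\Lambda$.

For a weight $j$ of $\mu$ and $x\in G$, it follows that $u_\mu(\Ad_x\zeta)$ is orthogonal to the $x$-translate of the $j$-weight space whenever $\zeta\in\Lambda\cap j^\perp$. This lattice spans $j^\perp$, by (A1), and the condition is polynomial in $\zeta$. So it holds for all $\zeta\in j^\perp$, which gives the proposition for every $\xi$.
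\end{proof}

\section{Tensors with mean zero along geodesics}\label{sec:alg}

\noindent
The last step is algebraic, and it is here that (A2) is used.

\begin{prop}\label{prop:alg}
Let $V$ be an irreducible unitary representation of $G/K$, and let $f:\mg\to V$ be a homogeneous quadratic polynomial with $f(\xi)\perp\ker(\xi\upharpoonright V)$ for all $\xi\in\mg$. Then $f(\xi)=\xi\cdot U(\xi)$ for some linear map $U:\mg\to V$.
\end{prop}

\begin{proof}
Let $\mO$ be the ring of polynomials on $\mg_\C$, and let $\mC$ be the cokernel of the endomorphism $U\mapsto\xi\cdot U(\xi)$ of $\mO\otimes V$. It suffices to show that the class $[f]\in\mC$ is zero, since we may then take the part of $U$ of degree one.

Let $V_j$ denote the weight spaces, and $d=\dim V_0$. An element of $\mg_\C$ is regular if its centralizer has dimension $\dim\mt$. We use two facts from Kostant's work \cite{Ko}. First, the non-regular elements form a subvariety of codimension at least three. Second, there are equivariant polynomial maps $\Phi_1,\dots,\Phi_d:\mg_\C\to V$ whose values at every regular element are linearly independent. Equivariance gives $\xi\cdot\Phi_k(\xi)=0$, and for generic $\xi$ these vectors span $\ker\xi$. So any polynomial solution of $\xi\cdot U(\xi)=0$ is a combination of the $\Phi_k$ with rational coefficients. These coefficients have no poles on the regular set, and are therefore polynomials. Hence
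$$0\longrightarrow\mO^d\stackrel{\Phi}{\longrightarrow}\mO\otimes V\stackrel{\xi}{\longrightarrow}\mO\otimes V\longrightarrow\mC\longrightarrow0$$
is exact.

Let $\mathfrak p$ be an associated prime of $\mC$. By the Auslander--Buchsbaum formula its height is the projective dimension of $\mC_{\mathfrak p}$, which is at most two. So its zero set meets the regular set. Then $\Phi$ splits after localizing at $\mathfrak p$, and the height is at most one. Thus $\mathfrak p=(a)$, with $a$ zero or irreducible. The connected semisimple group $\Ad(G)$ permutes the finitely many associated primes, so $a$ is an invariant polynomial.

Suppose that $[f]\ne0$, and let $\mathfrak p$ be any minimal prime over its annihilator. It is an associated prime of $\mC$, so $\mathfrak p=(a)$ as above. Let $f_j(x,\zeta)$ be the component in $V_j$ of $x^{-1}f(\Ad_x\zeta)$. By hypothesis it vanishes for $x\in G$ and $\zeta\in j^\perp\subset\mt$, and hence also on the complexifications. So $f_0=0$, and
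\begin{equation}\label{eq:U}
U=x\sum_{j\ne0}\frac{f_j(x,\zeta)}{i\la j,\zeta\ra}
\end{equation}
is holomorphic in $x\in G_\C$ and linear in $\zeta\in\mt_\C$. It solves $\xi\cdot U=f(\xi)$ at $\xi=\Ad_x\zeta$. Near a regular point of $\mt_\C$ we can choose $x$ and $\zeta$ as holomorphic functions of $\xi$. The ring of holomorphic germs is faithfully flat over the algebraic local ring, so $[f]$ vanishes in the localization at that point. Therefore $a$ has no regular zero in $\mt_\C$. In particular $a\ne0$, and the non-constant polynomial $a\upharpoonright\mt_\C$ must vanish on some root hyperplane $\alpha^\perp$.

Take a generic $\zeta\in\alpha^\perp$. By invariance, $a(\zeta+e_\alpha)=a(\zeta)=0$. The kernel of $\zeta+e_\alpha$ on $V$ is the kernel of $e_\alpha$ on the $\mathfrak{sl}_2$-module $\bigoplus_{j\in\R\alpha}V_j$, so its dimension is $d+\dim V_{\alpha/2}$. If $V_{\alpha/2}=0$, then $\xi$ has constant rank near $\zeta+e_\alpha$. In that case $\mC$ is locally free there, and $(a)$ cannot be an associated prime. Hence $\alpha/2$ is a weight of $V$.

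It follows that $\alpha$ pairs evenly with every coroot. So $\alpha$ is a long root of a simple ideal $\mg_1\cong\mathfrak{sp}(l)$, $l\ge1$, and $\alpha/2$ is a weight of its standard representation $\C^{2l}$. This is then a representation of $G/K$, and it splits off $\Symp(l)$ as a direct factor. By (A2), $l\ge2$. The weight $\alpha/2$ is not in the root lattice, and all weights of $V$ are congruent modulo that lattice. So $d=0$, and $\mg_1$ is determined by $V$.

Write $\xi=\xi_1+\xi'$, where $\xi_1\in(\mg_1)_\C$ and $\xi'$ lies in the complementary ideal. By Weyl invariance, $a\upharpoonright\mt_\C$ is divisible by the product of all the long roots of $\mg_1$, which is a multiple of $\det\xi_1$. Chevalley's restriction theorem and the irreducibility of $a$ give $\mathfrak p=(\det\xi_1)$. As $\mathfrak p$ was an arbitrary minimal prime, there is a least $m\ge1$ such that
$$(\det\xi_1)^mf(\xi)=\xi\cdot Q(\xi)$$
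for some polynomial $Q$. Since $d=0$, a generic $\xi$ is invertible on $V$. So $Q$ is homogeneous of degree $2lm+1$, and by minimality it is not divisible by $\det\xi_1$.

On the compact form $\mg$, \eqref{eq:U} gives $|Q(\xi)|\le C|\det\xi_1|^m|\xi|$. On $\Ad(G)\alpha^\perp$ the matrix $\xi_1$ has corank at least two, so $Q$ vanishes there to order $2m$. Use the symplectic form to identify $(\mg_1)_\C$ with the symmetric matrices of size $2l$. The variety $\{\xi:\operatorname{corank}\xi_1\ge2\}$ is irreducible of codimension three, and $\Ad(G)\alpha^\perp$ has real codimension three in $\mg$. The latter set is therefore Zariski dense in the former, and $Q$ vanishes to order $2m$ wherever $\xi_1$ has corank at least two.

Any singular symmetric matrix can be written as $\sum_{k=1}^{2l-1}z_kz_k^T$. The polynomial $Q(\sum t_kz_kz_k^T+\xi')$ in $t_1,\dots,t_{2l-1}$ is divisible by $\prod t_k^{2m}$. Since $l\ge2$, we have $2m(2l-1)>2lm+1$, so this polynomial is zero. Thus $Q$ vanishes wherever the irreducible polynomial $\det\xi_1$ does, and is divisible by it. This is a contradiction.
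\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:rigid}]
Let $u\perp\mL\mE$ be weakly isospectral, and let $\mu$ be an irreducible representation of $G/K$. Under right translation $E_\mu$ is a direct sum of copies of $\mu$. By Propositions~\ref{prop:zero} and~\ref{prop:alg} there are $Y^b\in E_\mu$ with $u_\mu(\xi)=2\xi_a\xi_bX_aY^b$, that is, $u_\mu=\mL Y$. If $\lambda_\mu\le J_0^2$, the real and imaginary parts of $Y$ lie in $\mE$, so $\|u_\mu\|^2=\la u,\mL Y\ra=0$. If $\lambda_\mu>J_0^2$, then $\beta\mL Y=\beta u_\mu=0$, so $Y=0$. Hence $u=0$.
\end{proof}

\begin{rem}
The strategy of passing from eigenvalues to integrals along geodesics, and from these to Lie derivatives, goes back to Guillemin and Kazhdan \cite{GK}, who used it for isospectral deformations in negative curvature. Statements of the type of Proposition~\ref{prop:alg} for symmetric spaces originate with Michel \cite{Mi} and were developed extensively by Gasqui and Goldschmidt \cite{GG}. The analogue for functions on compact Lie groups, where $\SU(2)$ is again exceptional, is due to Ilmavirta \cite{Il}. For related uses of modules of covariants, see \cite{Pa}.
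\end{rem}

\begin{thebibliography}{DDMO}

\bibitem[CdV]{CdV} Y. Colin de Verdi\`ere, \emph{Construction de laplaciens dont une partie finie du spectre est donn\'ee}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{20} (1987), 599--615.

\bibitem[DDMO]{DDMO} J. DeWitt, S. Durham, J. Marshall Reber and T. A. O'Hare, \emph{A finite Livshits theorem and local length spectrum rigidity}, arXiv:2609.23762.

\bibitem[GG]{GG} J. Gasqui and H. Goldschmidt, \emph{Radon transforms and the rigidity of the Grassmannians}, Ann. of Math. Stud. 156, Princeton Univ. Press, 2004.

\bibitem[GSS]{GSS} C. S. Gordon, D. Schueth and C. J. Sutton, \emph{Spectral isolation of bi-invariant metrics on compact Lie groups}, Ann. Inst. Fourier \textbf{60} (2010), 1617--1628.

\bibitem[GK]{GK} V. Guillemin and D. Kazhdan, \emph{Some inverse spectral results for negatively curved $2$-manifolds}, Topology \textbf{19} (1980), 301--312.

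\bibitem[Il]{Il} J. Ilmavirta, \emph{On Radon transforms on compact Lie groups}, Proc. Amer. Math. Soc. \textbf{144} (2016), 681--691.

\bibitem[Ko]{Ko} B. Kostant, \emph{Lie group representations on polynomial rings}, Amer. J. Math. \textbf{85} (1963), 327--404.

\bibitem[Ku]{Ku} R. Kuwabara, \emph{On the characterization of flat metrics by the spectrum}, Comment. Math. Helv. \textbf{55} (1980), 427--444.

\bibitem[La1]{La1} E. A. Lauret, \emph{Spectral uniqueness of bi-invariant metrics on symplectic groups}, Transform. Groups \textbf{24} (2019), 1157--1164.

\bibitem[La2]{La2} E. A. Lauret, \emph{The smallest Laplace eigenvalue of homogeneous $3$-spheres}, Bull. Lond. Math. Soc. \textbf{51} (2019), 49--69.

\bibitem[Mi]{Mi} R. Michel, \emph{Probl\`emes d'analyse g\'eom\'etrique li\'es \`a la conjecture de Blaschke}, Bull. Soc. Math. France \textbf{101} (1973), 17--69.

\bibitem[Pa]{Pa} D. I. Panyushev, \emph{Semi-direct products of Lie algebras and their invariants}, Publ. Res. Inst. Math. Sci. \textbf{43} (2007), 1199--1257.

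\bibitem[PRV]{PRV} K. R. Parthasarathy, R. Ranga Rao and V. S. Varadarajan, \emph{Representations of complex semi-simple Lie groups and Lie algebras}, Ann. of Math. (2) \textbf{85} (1967), 383--429.

\bibitem[Sch]{Sch} D. Schueth, \emph{Isospectral manifolds with different local geometries}, J. Reine Angew. Math. \textbf{534} (2001), 41--94.

\bibitem[Sh]{Sh} V. A. Sharafutdinov, \emph{Local audibility of a hyperbolic metric}, Sib. Math. J. \textbf{50} (2009), 929--944.

\bibitem[Si]{Si} B. Simon, \emph{The classical limit of quantum partition functions}, Comm. Math. Phys. \textbf{71} (1980), 247--276.

\bibitem[Ta]{Ta} S. Tanno, \emph{A characterization of the canonical spheres by the spectrum}, Math. Z. \textbf{175} (1980), 267--274.

\bibitem[Zw]{Zw} M. Zworski, \emph{Semiclassical analysis}, Grad. Stud. Math. 138, Amer. Math. Soc., 2012.

\end{thebibliography}

\end{document}
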